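\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\kl}{\mathrm{kl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Adv}{\mathsf{Adversary}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\nxt}{\mathsf{next}}

\title{The Round Complexity of Byzantine Agreement\\ Against a Weakly Adaptive Adversary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In Byzantine agreement, $n$ players must decide on a common bit although $t$ of them are corrupted. We study synchronous protocols in the full-information model against a \emph{weakly adaptive} rushing adversary. This adversary may corrupt players between rounds, but never in response to the coins of the current round. For $t=\Theta(n)$, the 1985 protocol of Chor and Coan takes $O(n/\log n)$ rounds.

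Against a static adversary, $O(\log n)$ rounds suffice. The known polynomial lower bounds, of Bar-Joseph and Ben-Or and of Efron, corrupt players after seeing their coins, and they are false without this ability. Can agreement be fast once it is taken away? We show that it cannot: for every constant $\eps>0$, tolerating $\eps n$ weakly adaptive corruptions requires $n/\exp((\log\log n)^{O(1)})=n^{1-o(1)}$ rounds. Thus the Chor--Coan protocol is optimal up to a factor of $n^{o(1)}$. The bound places no limit on messages, computation or private randomness.

The attack corrupts a Bernoulli sample of the players and reuses it in every round, paying only for what the protocol learns about it. It rests on a theorem about one-round coin flipping over arbitrary alphabets: a small constant fraction of the $m$ players can force one of the two outcomes, except with probability $m^{-\omega(1)}$.
\end{abstract}

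\section{Introduction}

Byzantine agreement \cite{PSL80} is the basic coordination task of fault-tolerant computing. Each of $n$ players holds a bit, and up to $t<n/3$ players behave arbitrarily. The honest players must decide on the same bit, which must be their input if they all had the same one. Deterministic protocols need $t+1$ synchronous rounds \cite{FL82}. We study how much randomness helps in the \emph{full-information} model, where the adversary is computationally unbounded and there are no private channels.

\paragraph{The adversarial environment.}
The answer depends on when the corrupted players are chosen. There are three natural options. In all of them the adversary is \emph{rushing}: corrupted players speak last in each round.
\begin{enumerate}
\item A \emph{static} adversary chooses before the execution. Then $O(\log n)$ rounds suffice, even for $t$ close to $n/3$ \cite{BPV06,GPV06}.
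\item A \emph{weakly adaptive} adversary may corrupt more players at the start of each round. It knows the entire past, but not the coins that are about to be flipped.
\item A \emph{strongly adaptive} adversary may look at the current coins, and only then corrupt players and replace their messages. Bar-Joseph and Ben-Or \cite{BB98} proved a lower bound of $\Omega(t/\sqrt{n\log n})$ rounds, which Efron \cite{Efr26} recently raised to $\Omega(t^2/(n\log n))$.
\end{enumerate}
The fast static protocols elect a small committee, which the second adversary simply corrupts. The protocol of Chor and Coan \cite{CC85} does withstand this adversary (on rushing, see also \cite{DP25}), and takes $O(n/\log n)$ expected rounds. For $t=\Theta(n)$ we know of no faster protocol, and of no published lower bound on the expected number of rounds that grows with $n$. This leaves the following question.

\begin{center}
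\emph{Is fast agreement possible if corruptions must precede the coin flips?}
\end{center}

\paragraph{A reason for hope.}
Ajtai and Linial \cite{AL93} constructed an almost balanced function of $n$ bits whose value is, with good probability, unaffected by any fixed coalition of $cn/\log^2 n$ players. Against a weakly adaptive adversary this is a one-round common coin. The standard reduction from agreement to a common coin \cite{Rab83,CC85} then gives $O(1)$ expected rounds for $t\le cn/\log^2n$. For the same $t$, a strongly adaptive adversary forces $n/\mathrm{polylog}(n)$ rounds. So the bounds of \cite{BB98,Efr26} fail in our model.

\paragraph{Attacking agreement protocols.}
This example shows what an attack must overcome. Controlling a single round may take $n/\log^2 n$ players, so the adversary cannot afford a new coalition in every round. It must reuse its players, while the protocol tries to identify them and ignore their coins. Moreover, one lost round may end the game. The attack on a single round must therefore fail with probability about $1/n$, while revealing only $n^{o(1)}$ bits about the coalition.

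\paragraph{The price of adaptivity.}
A related setting appears in the work of Ben-Eliezer and Yogev \cite{BY20} on sampling from adaptively chosen streams. Their adversary has the same timing as ours: it sees the past, and moves before the next coin. They show that a Bernoulli sample remains representative if its size is large compared to the logarithm of the number of tests it has to pass. Each test is a martingale controlled by its conditional variances, and a union bound pays for the choice of test. In short, adaptivity costs a description length.

Our attack parallels this principle, in the language of entropy, with the roles exchanged. The attacker holds a Bernoulli sample of the players, and the protocol is the adaptive party that tries to make this sample useless. We show that the sample can be kept useful at a cost of $O(1)$ new corruptions per bit that the protocol learns. The same principle appears in the analysis of one round. There we choose a set of coordinates in a data-dependent way, and bound a sum of conditional variances outside this set by paying for its short description.

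\subsection{Our Results}

Our main result is that a linear number of weakly adaptive corruptions forces an almost linear number of rounds.

\begin{theorem}\label{thm:main}
There is a constant $C$ for which the following holds. Let $n\ge16$, let $t=\eps n<n/3$ be a positive integer, and let
\[
1\le R\le n\cdot\exp\left(-\left(\eps^{-1}\ln\ln n\right)^{C}\right).
\]
For every $n$-player protocol there are inputs and a weakly adaptive adversary, corrupting at most $t$ players, for which the protocol reaches agreement within $R$ rounds with probability at most $1/100$.
\end{theorem}

The proof is given in Section~\ref{sec:attack}. The theorem covers protocols that err with constant probability as well as those that never err.

\paragraph{Forcing a one-round coin.}
The attack on a single round comes from the next theorem. We write $\bar S$ for the complement of $S$.

\begin{theorem}\label{thm:coalition}
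There is a constant $C_1$ for which the following holds. Let $0<\alpha\le1/2$ and $0<\delta\le1/100$, and let $m\ge\exp((\alpha^{-1}\ln\ln(1/\delta))^{C_1})$ be such that $\alpha m$ is an integer. For every finite probability space $\Sigma$ and every $g\colon\Sigma^m\to\{0,1\}$ there are a bit $b$ and a set $S\subseteq[m]$ of size $\alpha m$ such that, with probability at least $1-\delta$ over $\omega_{\bar S}$,
\[
\Pr[g(\omega)=b\mid\omega_{\bar S}]\ge(\delta/m)^{2m}.
\]
\end{theorem}

The proof is given in Section~\ref{sec:technical}. The point is the dependence on $\delta$: for constant $\alpha$ and $\delta=n^{-2}$, we may take $m=n^{o(1)}$. Even for uniform bits, the usual consequence of the theorem of Kahn, Kalai and Linial \cite{KKL88} has error $m^{-\Omega(\alpha)}$. If $b$ is prescribed in advance, an inverse polynomial error is in fact unavoidable for some balanced functions \cite{BKK14}.

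\subsection{Applications of Our Results}

\paragraph{Optimality of the Chor--Coan protocol.}
Theorem~\ref{thm:main} and the upper bound of \cite{CC85} determine the exponent of the round complexity.

\begin{corollary}
There is a constant $c>0$ such that, for $n/(\log n)^{c}\le t<n/3$, the optimal expected number of rounds against a weakly adaptive adversary is $n^{1-o(1)}$.
\end{corollary}

Indeed, any $c<1/C$ will do. The complexity therefore jumps from constant to almost linear while $t$ changes by a polylogarithmic factor. We do not locate this jump more precisely. For constant $\eps$, a gap of $\exp((\log\log n)^{O(1)})$ remains between the two bounds.

\paragraph{Sets with a small edge boundary.}
Applying Lemma~\ref{lem:boost} below to the uniform distribution on a set, with $\gamma=1/(2L)$, gives a statement of the kind conjectured by Kahn and Kalai \cite{KK07}.

\begin{corollary}
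Let $A\subseteq\{\pm1\}^d$ have density $0<\mu<1$. Suppose that the average point of $A$ has at most $L\ln(1/\mu)$ neighbors outside $A$, where $L\ge2$. Then deleting some $\exp(L^{O(1)})\ln(1/\mu)$ coordinates projects $A$ onto a set of density at least $\sqrt\mu$.
\end{corollary}

\subsection{Related Work}

\paragraph{Lower bounds for agreement.}
The closest work is that of Efron \cite{Efr26}, which nearly matches the protocol of Dufoulon and Pandurangan \cite{DP25}. It shows that a strongly adaptive adversary can force any event of probability $p$ with $O(\sqrt{n\log(1/p)})$ expected corruptions. A weakly adaptive adversary cannot do this. For example, if each player volunteers with probability $1/n$, it cannot ensure that nobody does. Efron's bound is quantitatively stronger than ours, while ours holds against a much weaker adversary. For static adversaries, \cite{CMS89,CHMOS19} bound the probability of halting within a given number of rounds. Our valency and hybrid arguments follow \cite{FL82,BB98}.

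\paragraph{Collective coin flipping.}
Haitner and Karidi-Heller \cite{HK20} attack many-turn coin flipping with a random coalition that acts gently and is replenished over time. Our reserve of corrupted players is in this spirit. For constant $\delta$, coalitions over general product spaces are the subject of a conjecture of Friedgut \cite{Fri04}; see also \cite{FHHHZ19}. We claim no priority in that regime, since our application needs a superpolynomially small error. Shrinking an alphabet by random sampling appears in \cite{GKP15}.

\paragraph{Influences and entropy.}
We borrow monotone rearrangement from \cite{BKKKL92}, and the entropy form of hypercontractivity from \cite{Nai14}. Conditioning on a small random sample to remove correlations is known as pinning \cite{Mon08,RT12}. Lemma~\ref{lem:boost} and Claim~\ref{clm:halve} can be viewed as small-set counterparts of the junta theorems of Friedgut \cite{Fri98} and Austin \cite{Aus16}.

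\subsection{Paper Organization}
Section~\ref{sec:model} defines the model, and Section~\ref{sec:prelim} collects the inequalities we use. Section~\ref{sec:technical} states the main technical lemma, derives Theorem~\ref{thm:coalition} from it, and then proves it. Section~\ref{sec:attack} describes and analyzes the attack.

\section{The Adversarial Model for Agreement}\label{sec:model}

There are $n$ players, connected by point-to-point channels. Each has a local state, which is initially determined by its input bit and may later record an irrevocable decision. Coins are drawn independently from a finite probability space $(\Omega,P)$ of arbitrary size.\footnote{A countable space reduces to a finite one by conditioning all $nR$ coins on a finite set of probability close enough to $1$.} We also write $P$ for the product measure. The protocol plays the following game against $\Adv$, who may corrupt $t$ players in total.

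\paragraph{Rules of the game:} In each round $r=1,2,\ldots$:
\begin{enumerate}
\item $\Adv$, who knows everything that has happened so far, may corrupt more players.
\item Every honest player draws a fresh coin, and computes its outgoing messages from its state and this coin.
\item $\Adv$ sees these coins and messages, and chooses the messages of the players that are already corrupted.
\item All messages are delivered. Every honest player computes its new state from its old state, its coin and the messages it received.
\end{enumerate}

\begin{definition}[Reaching agreement]
An execution \emph{reaches agreement within $R$ rounds} if all players that are honest after round $R$ have decided on the same bit by then, and this bit equals their common input if they had one.
\end{definition}

A \emph{configuration} is any tuple of $n$ local states. We write $\nxt_r(\mathcal C,z)$ for the configuration obtained from $\mathcal C$ when all players follow the protocol in round $r$ with coins $z\in\Omega^n$.

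\section{Technical Preliminaries}\label{sec:prelim}

Entropy $H$, mutual information $I$ and relative entropy $\KL$ use natural logarithms. We write $h(q)$ for the binary entropy, so $h(q)\le2\sqrt q$, and $\kl(p\|q)$ for the relative entropy of two Bernoulli distributions. The Bernoulli distribution $\nu_p$ on subsets of $[n]$ includes each element independently with probability $p$.

We freely use the chain rule and the convexity of $\KL$. In particular, conditioning on more variables cannot decrease the expected divergence from a given reference distribution. We also use the variational inequality
\begin{equation}\label{eq:var}
\E_\mu f\le\KL(\mu\|\nu)+\ln\E_\nu e^f.
\end{equation}
It implies, for distributions $a,b,c$ and numbers $q,\alpha\in[0,1]$, that
\begin{equation}\label{eq:triangle}
\KL(a\|c)\le2\,\KL(a\|b)+\chi^2(b\|c)
\qquad\text{and}\qquad
q\le\kl(q\|\alpha)+2\alpha .
\end{equation}
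For the first, write $\KL(a\|c)=\KL(a\|b)+\E_a\ln(b/c)$ and take $f=\ln(b/c)$, $\nu=b$. For the second, take $f$ to be the identity on $\{0,1\}$. Finally, $\kl(p\|\beta)\ge(\beta-p)^2/(2\beta)$ for $p\le\beta$.

For $x\in\{\pm1\}^d$ and $0<\sigma<1/2$, let $\mathcal N_\sigma(x)$ be the distribution obtained by flipping each bit of $x$ independently with probability $\sigma$.

\begin{theorem}[Two-function hypercontractivity; see {\cite[Chapter 10]{ODo14}}]\label{thm:hyper}
Let $x$ be uniform in $\{\pm1\}^d$, let $z\sim\mathcal N_\sigma(x)$, and let $p=2-2\sigma$. Then $\E[f(x)g(z)]\le\|f\|_p\|g\|_p$ for all real functions $f,g$.
\end{theorem}

For an arbitrary pair $(X,Z)$ of random vectors in $\{\pm1\}^d$, define
\[
D(X)=d\ln2-H(X),\qquad
\Delta_\sigma(Z\mid X)=\E\,\KL\big(\mathrm{law}(Z\mid X)\,\|\,\mathcal N_\sigma(X)\big).
\]
The quantities $D(X\mid\ell)$ and $\Delta_\sigma(Z\mid X,\ell)$ are obtained by conditioning on a further variable $\ell$ and averaging. Thus $D(X\mid\ell)=D(X)+I(\ell;X)$ and $\Delta_\sigma(Z\mid X,\ell)=\Delta_\sigma(Z\mid X)+I(\ell;Z\mid X)$. By the chain rule, the divergence $\Theta$ of $(X,Z)$ from the pair $(x,z)$ of Theorem~\ref{thm:hyper} is
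\begin{equation}\label{eq:chain}
\Theta=D(X)+\Delta_\sigma(Z\mid X)=D(Z)+\Delta_\sigma(X\mid Z).
\end{equation}

\begin{lemma}\label{lem:twosided}
Every pair $(X,Z)$ satisfies $\sigma D(X)\le\Delta_\sigma(Z\mid X)+\Delta_\sigma(X\mid Z)$.
\end{lemma}
\begin{proof}
Let $f^p$ and $g^p$ be the densities of $X$ and $Z$ with respect to the uniform measure. Applying \eqref{eq:var} to $\ln(f(x)g(z))$, and then Theorem~\ref{thm:hyper}, gives $\Theta\ge(D(X)+D(Z))/p$. By \eqref{eq:chain}, the right-hand side of the lemma is $2\Theta-D(X)-D(Z)\ge(2/p-1)D(X)\ge\sigma D(X)$.
\end{proof}

\section{Forcing a One-Round Coin: Main Technical Result}\label{sec:technical}

For a random vector $X\in\{\pm1\}^d$, write $X_{-i}$ for all coordinates but the $i$-th. The \emph{total bias} of $X$ is $\sum_i\E\,|\E[X_i\mid X_{-i}]|$. Our main lemma says that if the total bias is small, then the support becomes large once a few coordinates are ignored.

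\begin{lemma}\label{lem:boost}
There is a constant $C_0$ for which the following holds. Let $N>0$ and $0<\gamma\le1/2$, and let $X^0\in\{\pm1\}^d$ have total bias at most $N$. Then there is a set $J\subseteq[d]$ with $|J|\le N\exp(\gamma^{-C_0})$ such that at least an $e^{-\gamma N}$ fraction of $\{\pm1\}^d$ agrees outside $J$ with some point in the support of $X^0$.
\end{lemma}

We postpone the proof to Section~\ref{sec:boostproof}, and first derive Theorem~\ref{thm:coalition}.

\subsection{From the Lemma to Coalitions}

Let $M\ge2$ be a power of two. For $A\subseteq\Z^m$ and $j\in\Z$, let $\mu_j(A)=\Pr[x+j\mathbf 1\in A]$, where $x$ is uniform in $[M]^m$. Let $A^J$ be the set of points that agree outside $J$ with a point of $A$. We call $A$ an \emph{up-set} if it is closed under increasing coordinates; down-sets are defined symmetrically.

\begin{claim}\label{clm:halve}
There is a constant $C_2$ such that, if $A$ is an up-set with $\mu_j(A)\ge e^{-K}$ for some $K>0$, then $\mu_{j+1}(A^J)\ge e^{-K/2}$ for some $J$ with $|J|\le K\exp(M^{C_2})$.
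\end{claim}
\begin{proof}
By translation we may take $j=0$. Let $\xi\in\{0,1\}^m$ have independent coordinates of mean $\lambda$, and put $a(\lambda)=\Pr[x+\xi\in A]$. Since $\ln a(1)-\ln a(0)\le K$, we can fix $\lambda\in(0,1)$ with $a'(\lambda)\le Ka(\lambda)$.

Consider the set of values in $[M+1]$ that, placed in coordinate $i$, complete $(x+\xi)_{-i}$ to a point of $A$. Let $\mathcal E_i$ be the event that this set is neither empty nor all of $[M+1]$. On $\mathcal E_i$ exactly one value of $x_i$ makes $\xi_i$ pivotal, and otherwise none does. Hence $a'(\lambda)=\sum_i\Pr[\mathcal E_i]/M$.

Let $X^0$ be $x$ conditioned on $x+\xi\in A$, with each coordinate written as $\log_2M$ bits. Given a value of $(x_{-i},\xi_{-i})$ outside $\mathcal E_i$, the $i$-th coordinate is still uniform. By Jensen's inequality, each of its bits contributes at most $\Pr[\mathcal E_i]/a(\lambda)$ to the total bias. The total bias is therefore at most $N=M^2K$.

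Apply Lemma~\ref{lem:boost} with $\gamma=1/(2M^2)$, and let $J$ consist of the coordinates that contain one of the resulting bits. Every $x'$ in the support of $X^0$ has $x'+\mathbf 1\in A$. So $x+\mathbf 1\in A^J$ with probability at least $e^{-\gamma N}=e^{-K/2}$.
\end{proof}

For $f\colon[W]^m\to\{0,1\}$, let $p_b(S)$ be the probability that $f$ is identically $b$ once the coordinates outside $S$ are fixed uniformly at random. This probability is nonincreasing in $S$.

\begin{claim}\label{clm:plain}
Let $\alpha,\delta,m$ be as in Theorem~\ref{thm:coalition}. For every $W$ and every $f\colon[W]^m\to\{0,1\}$ there are a bit $b$ and a set $S$ of size $\alpha m$ with $p_b(S)\le\delta/2$.
\end{claim}
\begin{proof}
Suppose that $p_b(S)>\delta/2$ for both bits and all $|S|\le\alpha m$. Put $K=\ln(5/\delta)$, $T=\lceil\log_2(10K)\rceil$ and $G=2T+1$. Let $M$ be the least power of two with $M\ge4G/\alpha$, and put $k=2K\exp(M^{C_2})$. Since $M=O(\alpha^{-1}\ln K)$, a large enough $C_1$ guarantees that
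\begin{equation}\label{eq:room}
(200K+1)k\le\alpha m/2.
\end{equation}

\paragraph{Step 1: Making $f$ monotone.}
Sort every line in direction $i$ so that its zeros come first. This does not change $p_b(S)$ if $i\in S$. If $i\notin S$, fix the coordinates outside $S\cup\{i\}$, and consider the lines indexed by the assignments to $S$. The number of positions where all these lines equal $b$ is at most the smallest number of $b$'s on one of them, with equality after sorting. So $p_b(S)$ does not decrease. Sorting also preserves monotonicity in the other directions. We may thus assume that $f$ is nondecreasing.

\paragraph{Step 2: Coalitions as shifts.}
Put $M'=M-G$. By duplicating letters we may assume that $M'$ divides $W$. Split $[W]$ into $M'$ equal consecutive intervals. For $1\le y\le M'$, let $\psi(y)$ be the largest letter of the $y$-th interval. Let $\psi(y)=1$ for $y\le0$ and $\psi(y)=W$ for $y>M'$. Every letter of the $y$-th interval then lies between $\psi(y-1)$ and $\psi(y)$.

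Define $F(y)=f(\psi(y_1),\ldots,\psi(y_m))$ on $\Z^m$. Let $y^{S\uparrow}$ and $y^{S\downarrow}$ denote $y$ with the coordinates in $S$ set to $M'$ and to $0$, respectively. Consider the up-set and the down-set
\[
U_1(S)=\{y:F(y^{S\downarrow})=1\},\qquad U_0(S)=\{y:F(y^{S\uparrow})=0\}.
\]
Both shrink as $S$ grows.

Under $\mu_{-G}$, each coordinate is nonpositive with probability $G/M\le\alpha/4$, and is otherwise the interval index of a uniform letter. Under $\mu_{-1}$, each coordinate is at least $M'$ with probability $G/M$, and is otherwise the interval index of a uniform letter minus one. In both cases, by Markov's inequality, with probability at least $1/2$ there are at most $\alpha m/2$ coordinates of the first kind. Adding them to $S$ and using monotonicity, we get
\begin{equation}\label{eq:large}
\mu_{-G}(U_1(S))\ge\delta/4\quad\text{and}\quad\mu_{-1}(U_0(S))\ge\delta/4
\qquad\text{whenever }|S|\le\alpha m/2.
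\end{equation}

\paragraph{Step 3: A stable set.}
Start with $S=\emptyset$. As long as adding some $k$ or fewer elements to $S$ multiplies one of the two measures in \eqref{eq:large} by less than $0.99$, add them. While $|S|\le\alpha m/2$, the product of the two measures is at least $e^{-2K}$. By \eqref{eq:room}, the process stops within $200K$ steps, at a set $S$ to which \eqref{eq:large} applies. Fix this set.

\paragraph{Step 4: Two coalitions that survive each other.}
For sets $J_0,J_1$ of size at most $k$, and for $y\sim\mu_{-T-1}$, define
\[
a_1(J_0,J_1)=\Pr[y^{J_1\uparrow}\in U_1(S\cup J_0)],\qquad
a_0(J_0,J_1)=\Pr[y^{J_0\downarrow}\in U_0(S\cup J_1)].
\]
We have $(y^{J_1\uparrow})^{(S\cup J_0)\downarrow}\le(y^{J_0\downarrow})^{(S\cup J_1)\uparrow}$ coordinatewise. Since $F$ is monotone, the two events are disjoint, and $a_0+a_1\le1$.

Now take any distribution over sets $J_0$, and let
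\[
A=\{y:\Pr\nolimits_{J_0}[y\in U_1(S\cup J_0)]\ge0.9\}.
\]
This is an up-set. Step 3 and Markov's inequality give $\mu_{-G}(A)\ge0.9\,\mu_{-G}(U_1(S))\ge e^{-K}$. Applying Claim~\ref{clm:halve} $T$ times, we obtain $J_1$ of size at most $k$ with $\mu_{-T-1}(A^{J_1})\ge e^{-0.1}\ge0.9$. Membership in $A$ depends only on the values $\psi(y_i)$, so $y\in A^{J_1}$ implies $y^{J_1\uparrow}\in A$. Hence $\E_{J_0}\,a_1(J_0,J_1)\ge0.81$.

By the minimax theorem, there is a distribution over sets $J_1$ with $\E_{J_1}a_1(J_0,J_1)\ge0.81$ for every $J_0$. Apply the argument of the previous paragraph to this distribution, with the order reversed, shifting down from $\mu_{-1}$ to $\mu_{-T-1}$. It yields a set $J_0$ with $\E_{J_1}a_0(J_0,J_1)\ge0.81$. This contradicts $a_0+a_1\le1$.
\end{proof}

Claim~\ref{clm:plain} says that the coalition usually has \emph{some} winning move. To show that it has many, we apply the claim to a sample of the alphabet that is representative for all coalitions at once.

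\begin{proof}[Proof of Theorem~\ref{thm:coalition}]
Put $\eta=(\delta/m)^{2m}$. Suppose that for each of the at most $2^{m+1}$ pairs $(S,b)$, the set
\[
\mathcal R_{S,b}=\{\omega:\Pr[g=b\mid\omega_{\bar S}]<\eta\}
\]
has probability greater than $\delta$. Draw $W=\lceil8(m+3)/\delta\rceil$ independent samples from $\Sigma$ for each coordinate. They form a grid of points indexed by $[W]^m$.

The grid splits into cyclic diagonals, each consisting of $W$ independent points of $\Sigma^m$. By Jensen's inequality, the exponential moment bound behind Chernoff's inequality passes from one diagonal to their average, as in \cite{Hoe63}. So the probability that at most a $\delta/2$ fraction of the grid lies in $\mathcal R_{S,b}$ is at most $e^{-\delta W/8}\le e^{-m-3}$. The probability that some grid point lies in $\mathcal R_{S,b}\cap g^{-1}(b)$ is at most $\eta W^m\le(17\delta/m)^m$.

By a union bound, some grid avoids all these events. Membership in $\mathcal R_{S,b}$ does not depend on the coordinates in $S$. The restriction of $g$ to this grid therefore has $p_{1-b}(S)>\delta/2$ for all $(S,b)$, contradicting Claim~\ref{clm:plain}.
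\end{proof}

\subsection{Proof of Lemma~\ref{lem:boost}}\label{sec:boostproof}

We consider the random set $\Gamma$ of coordinates that remain noticeably biased after some noise is added. Hypercontractivity shows that $\Gamma$ has entropy $O_\gamma(N)$, so a sparse Bernoulli sample of $\Gamma$ suffices to locate most of it. We then show that conditioning on this sample is cheap.

Fix the parameters
\[
s=1/\lceil(60/\gamma)^2\rceil,\qquad\theta=s^3,\qquad\sigma=s^4,\qquad q=s^{16},\qquad\tau=\exp(-s^{-26}).
\]
Let $X^1\sim\mathcal N_s(X^0)$, and let $X^{a+1}\sim\mathcal N_\sigma(X^a)$ for $1\le a\le s^{-3}$. For $a\ge1$ we have $X^a\sim\mathcal N_{s_a}(X^0)$ with $s\le s_a\le2s$, and
\[
\E[X^a_i\mid X^a_{-i}]=(1-2s_a)\,\E\big[\,\E[X^0_i\mid X^0_{-i}]\;\big|\;X^a_{-i}\big].
\]
So $X^a$ has total bias at most $N$, and $Q_a=\sum_i\E[(\E[X^a_i\mid X^a_{-i}])^2]$ lies in $[0,N]$. Choose $a\le s^{-3}$ with $Q_a-Q_{a+1}\le s^3N$, and write $X=X^a$ and $Z=X^{a+1}$. Define
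\[
u_i=\E[X_i\mid X_{-i}],\qquad v_i=\E[X_i\mid X_{<i},Z_{-i}],\qquad w_i=\E[X_i\mid Z_{-i}].
\]
Since $u_i$ also equals $\E[X_i\mid X_{-i},Z_{-i}]$, the sequence $w_i,v_i,u_i$ is a martingale. All three are at most $1-2s$ in absolute value, and each of the vectors $u,v,w$ has expected $\ell_1$-norm at most $N$. Moreover, $Q_{a+1}=(1-2\sigma)^2\sum_i\E w_i^2$. The orthogonality of martingale increments gives
\begin{equation}\label{eq:close}
\sum_i\E\big[(u_i-v_i)^2+(v_i-w_i)^2\big]\le Q_a-Q_{a+1}\le s^3N.
\end{equation}

Let $\Gamma=\{i:|u_i|\ge\theta\text{ and }|w_i|\ge\theta\}$, and let $\ell$ contain each element of $\Gamma$ independently with probability $q$. The set $\Gamma$ is contained in $\{i:|u_i|\ge\theta\}$, which is determined by $X$ and has expected size at most $N/\theta$. The same is true with $w$ and $Z$. By subadditivity of entropy,
\begin{equation}\label{eq:lists}
H(\Gamma\mid X),\ H(\Gamma\mid Z)\le N/\theta
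\qquad\text{and}\qquad
H(\ell\mid X),\ H(\ell\mid Z)\le h(q)N/\theta.
\end{equation}
Finally, let $\pi_i=\Pr[i\in\Gamma\mid\ell\setminus\{i\}]$ and $J=\{i:\pi_i\ge\tau\}$. The set $J$ is determined by $\ell$, and $\E|J|\le\E|\Gamma|/\tau\le N/(\theta\tau)$.

\begin{claim}\label{clm:variance}
$\E\sum_{i\notin J}v_i^2\le10s^3N$.
\end{claim}

\begin{claim}\label{clm:deficiency}
$D(X_{\bar J}\mid\ell)\le16sN$.
\end{claim}

We first finish the proof assuming these claims.

\begin{proof}[Proof of Lemma~\ref{lem:boost}]
It remains to pass from $X$ back to $X^0$. A $\pm1$ bit of mean $\beta$ has divergence
\[
\varphi(\beta)=\sum_{j\ge1}\frac{\beta^{2j}}{2j(2j-1)}\le\beta^2
\]
from the uniform bit. With $\rho=1-2s_a$, this series gives $\varphi(\beta)-\varphi(\rho\beta)\le\beta^2(\varphi(1)-\varphi(\rho))=\beta^2h(s_a)$. Add the noise to $X^0$ one coordinate at a time, and put $\beta_i=\E[X^0_i\mid X_{<i},X^0_{>i}]$. Then $\sum_i\E|\beta_i|\le N$ by Jensen's inequality, and \eqref{eq:chain} gives
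\[
\Delta_{s_a}(X^0\mid X)=D(X^0)-D(X)=\sum_i\E[\varphi(\beta_i)-\varphi(\rho\beta_i)]\le h(s_a)N\le3\sqrt s\,N.
\]
Given $X$, the variables $\ell$ and $X^0$ are independent. Using \eqref{eq:chain} conditioned on $\ell$, and then convexity, we get
\[
D(X^0_{\bar J}\mid\ell)\le D(X_{\bar J}\mid\ell)+\Delta_{s_a}(X^0_{\bar J}\mid X_{\bar J},\ell)
\le16sN+\Delta_{s_a}(X^0\mid X)\le19\sqrt s\,N.
\]
By Markov's inequality, there is a value of $\ell$ for which the divergence of $X^0_{\bar J}$ from uniform is at most $60\sqrt sN\le\gamma N$, and for which $|J|\le3N/(\theta\tau)\le N\exp(\gamma^{-C_0})$. A distribution with divergence at most $\gamma N$ from uniform has a support of density at least $e^{-\gamma N}$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:variance}]
We begin by bounding $H(\Gamma)$. By the chain rule and convexity, $D(X)\le\sum_i\E\varphi(u_i)\le N$. Since $\Delta_\sigma(Z\mid X)=0$, \eqref{eq:chain} gives $\Delta_\sigma(X\mid Z)\le N$. Lemma~\ref{lem:twosided}, conditioned on $\Gamma$, and \eqref{eq:lists} now give
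\[
\sigma I(\Gamma;X)\le\sigma D(X\mid\Gamma)\le I(\Gamma;Z\mid X)+N+I(\Gamma;X\mid Z)\le3N/\theta.
\]
Hence $H(\Gamma)=I(\Gamma;X)+H(\Gamma\mid X)\le4N/(\theta\sigma)$.

Given $\ell\setminus\{i\}$, the element $i$ belongs to $\ell$ with probability $q\pi_i$. So $H(\ell)\ge\sum_i\E h(q\pi_i)$, while $H(\ell\mid\Gamma)=h(q)\sum_i\E\pi_i$. The concavity of $-(1-x)\ln(1-x)$ gives $h(q\pi)-\pi h(q)\ge q\pi\ln(1/\pi)$. Therefore
\[
H(\Gamma)\ge I(\Gamma;\ell)\ge q\sum_i\E[\pi_i\ln(1/\pi_i)]
\ge q\ln(1/\tau)\sum_i\E[\pi_i\mathbf 1_{\pi_i<\tau}]
=q\ln(1/\tau)\,\E|\Gamma\setminus J|.
\]
With our parameters, $\E|\Gamma\setminus J|\le4s^3N$.

Now let $i\notin\Gamma$. If $|v_i|\le2\theta$, then $v_i^2\le2\theta|v_i|$. Otherwise one of $u_i,w_i$ is at distance at least $|v_i|/2$ from $v_i$. By \eqref{eq:close}, $\E\sum_{i\notin\Gamma}v_i^2\le2\theta N+4s^3N=6s^3N$. Adding the two bounds proves the claim.
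\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:deficiency}]
Condition on $\ell$, which fixes $J$, and apply Lemma~\ref{lem:twosided} to $(X_{\bar J},Z_{\bar J})$. By convexity and \eqref{eq:lists}, the first term on its right-hand side satisfies
\[
\Delta_\sigma(Z_{\bar J}\mid X_{\bar J},\ell)\le\Delta_\sigma(Z\mid X,\ell)=I(\ell;Z\mid X)\le h(q)N/\theta.
\]
For the second term, let $a_i$ be the law of $X_i$ given $(X_{<i},Z,\ell)$, let $b_i$ be its law given $(X_{<i},Z)$, and let $c_i=\mathcal N_\sigma(Z_i)$. By Bayes' rule,
\[
b_i(x)=c_i(x)\,\frac{1+v_ix}{1+(1-2\sigma)v_iZ_i}.
\]
The denominator is at least $2s$, and $x$ has variance at most $4\sigma$ under $c_i$. So $\chi^2(b_i\|c_i)\le\sigma v_i^2/s^2$. Also, $\sum_i\E\,\KL(a_i\|b_i)=I(\ell;X\mid Z)$. The chain rule, convexity and \eqref{eq:triangle} give
\[
\Delta_\sigma(X_{\bar J}\mid Z_{\bar J},\ell)\le\E\sum_{i\notin J}\KL(a_i\|c_i)
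\le2I(\ell;X\mid Z)+\frac{\sigma}{s^2}\,\E\sum_{i\notin J}v_i^2 .
\]
By \eqref{eq:lists} and Claim~\ref{clm:variance}, this is at most $2h(q)N/\theta+10\sigma sN$. Altogether,
\[
D(X_{\bar J}\mid\ell)\le\frac{3h(q)N}{\theta\sigma}+10sN\le16sN.\qedhere
\]
\end{proof}

\section{An Adaptive Attack on Agreement}\label{sec:attack}

In this section we prove Theorem~\ref{thm:main}. Since $R\ge1$ and $\eps^{-1}\ln\ln n\ge3$, taking $C$ large lets us assume that $n>1000$. Put
\[
\alpha=1/\lceil1000/\eps\rceil,\qquad\beta=4\alpha,\qquad\delta=n^{-2}.
\]
Let $m$ be the least multiple of $1/\alpha$ allowed by Theorem~\ref{thm:coalition}, and put
\[
\eta=(\delta/m)^{2m},\qquad\kappa=\ln\big((n+2)/\eta^2\big).
\]
Then $m+1\le\kappa=O(m\ln(mn))$. For a large enough $C$, the bound on $R$ gives
\begin{equation}\label{eq:budget}
\beta n\le t/250\qquad\text{and}\qquad11\kappa R\le t/250.
\end{equation}

Call a set $B\subseteq[n]$ \emph{$b$-good} for $f\colon\Omega^n\to\{0,1\}$ if, with probability at least $1-\delta$ over $x_{\bar B}$, we have $\Pr[f=b\mid x_{\bar B}]\ge\eta$. The first claim says that a Bernoulli sample of the players has a noticeable chance of being good.

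\begin{claim}\label{clm:good}
For every $f\colon\Omega^n\to\{0,1\}$ there is a bit $b$ such that $B\sim\nu_\alpha$ is $b$-good for $f$ with probability at least $2^{-m-1}$.
\end{claim}
\begin{proof}
Assign the players to $m$ groups by a uniformly random map $\zeta\colon[n]\to[m]$. Give group $j$ a value $\omega_j\in\Omega^n$, and let player $i$ use the $i$-th coordinate of $\omega_{\zeta(i)}$. This turns $f$ into a function of $m$ independent variables. By Theorem~\ref{thm:coalition}, for every $\zeta$ there is a pair $(S,b)$ with $|S|=\alpha m$ such that $\zeta^{-1}(S)$ is $b$-good. Some fixed pair serves at least a $2^{-m-1}$ fraction of the maps. For a fixed $S$, the set $\zeta^{-1}(S)$ has distribution $\nu_\alpha$.
\end{proof}

$\Adv$ will hold a random \emph{reserve} $V$ of corrupted players, from which it draws almost all of its coalitions. The second claim says that repairs to the reserve are paid for by its divergence from a Bernoulli sample.

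\begin{claim}\label{clm:reserve}
Every random set $V\subseteq[n]$ can be randomly enlarged to a set $V'\supseteq V$ with the following properties.
\begin{enumerate}
\item $\E|V'\setminus V|\le8\big(\KL(V\|\nu_\beta)-\KL(V'\|\nu_\beta)\big)$.
\item For every distribution $\mu$ on subsets of $[n]$, there is a coupling of $V'$ with $B\sim\mu$ in which $\E|B\setminus V'|\le\KL(\mu\|\nu_\alpha)$.
\end{enumerate}
\end{claim}
\begin{proof}
Write $V_{<i}=V\cap[i-1]$, and let $p_i=\Pr[i\in V\mid V_{<i}]$. Call $i$ \emph{depleted} if $p_i<\beta/2$, and let $L$ be the expected number of depleted elements. Add each depleted $i\notin V$ independently with probability $(\beta-p_i)/(1-p_i)$. Then $\E|V'\setminus V|\le\beta L$.

Given $V_{<i}$ and $V'_{<i}$, the probability $p'_i$ that $i\in V'$ equals $\beta$ if $i$ is depleted, and $p_i$ otherwise. A depleted element has $\kl(p_i\|\beta)\ge\beta/8$. By the chain rule and convexity,
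\[
\KL(V'\|\nu_\beta)\le\sum_i\E\,\kl(p'_i\|\beta)\le\KL(V\|\nu_\beta)-\beta L/8.
\]
This proves the first property.

For the second, note that $\Pr[i\in V'\mid V'_{<i}]\ge\beta/2=2\alpha$ always. Let $q_i=\Pr[i\in B\mid B_{<i}]$. Generate both sets element by element, comparing the two conditional probabilities with a common uniform number in $[0,1]$. By \eqref{eq:triangle},
\[
\E|B\setminus V'|\le\sum_i\E\max(q_i-2\alpha,0)\le\sum_i\E\,\kl(q_i\|\alpha)=\KL(\mu\|\nu_\alpha).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We define the \emph{valency} of a configuration by backward induction. Let $\val_R(\mathcal C)=1$ if more than $n/2$ players have decided $1$ in $\mathcal C$, and let $\val_R(\mathcal C)=0$ otherwise. For $r\le R$, let $\val_{r-1}(\mathcal C)$ be a bit that Claim~\ref{clm:good} provides for the function $z\mapsto\val_r(\nxt_r(\mathcal C,z))$.

A \emph{split pair} consists of configurations $\mathcal C^0,\mathcal C^1$ of valencies $0$ and $1$ that differ in the state of a single player, called the \emph{pivot}.

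Assume for now that the all-zero and all-one inputs have valencies $0$ and $1$, respectively. Changing the inputs one at a time gives a split pair, and we run the protocol from its first member $\mathcal C^0$. After each round, $\Adv$ will hold a split pair whose first member contains the true states of all honest players. Its strategy appears in Figure~\ref{fig:attack}. We first analyze it without a limit on corruptions.

\begin{figure}[ht]
\fbox{\begin{minipage}{0.96\linewidth}
\begin{center}\textbf{The attack}\end{center}
Corrupt a reserve $V\sim\nu_\beta$. Round $r$ produces a \emph{record} $Y_r$, and the earlier records $Y_{<r}$ determine the current split pair $(\mathcal C^0,\mathcal C^1)$. Put $f_b(z)=\val_r(\nxt_r(\mathcal C^b,z))$.

\smallskip
\emph{Before the coins of round $r$:}
\begin{enumerate}
\item Enlarge $V$ to $V'$, applying Claim~\ref{clm:reserve} to the law of $V$ given $Y_{<r}$.
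\item For $b=0,1$, let $\mu^b$ be $\nu_\alpha$ conditioned on being $b$-good for $f_b$. Draw $B_b\sim\mu^b$ through its coupling with $V'$.
\item Corrupt $V'\cup B_0\cup B_1$ and the pivot. Set $V\gets V'$.
\end{enumerate}
\emph{After seeing the coins $x\in\Omega^n$, where corrupted players also draw fresh coins:}
\begin{enumerate}\setcounter{enumi}{3}
\item If $\Pr[f_b=b\mid x_{\bar B_b}]<\eta$ for some $b$, record $\bot$ and give up. Otherwise, for $b=0,1$, obtain $z^b$ from $x$ by redrawing the coins in $B_b$ conditioned on $f_b(z^b)=b$.
\item Let $z^{[j]}=(z^1_{\le j},z^0_{>j})$, and consider the sequence
\[
(\mathcal C^0,z^0),\ (\mathcal C^1,z^{[0]}),\ (\mathcal C^1,z^{[1]}),\ \ldots,\ (\mathcal C^1,z^{[n]}).
\]
Let $(\mathcal C^1,z^{[j]})$ be the first term whose image under $\nxt_r$ has valency $1$. Call this image $\mathcal D'$, and call the image of the preceding term $\mathcal D$. Record $(0,z^0)$ if $j=0$, and $(j,z^{[j-1]},z^1_j)$ otherwise.
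\item Let $\mathcal D_l$ take the states of the first $l$ players from $\mathcal D'$ and the others from $\mathcal D$. For the first $l$ with $\val_r(\mathcal D_l)=1$, the new split pair is $(\mathcal D_{l-1},\mathcal D_l)$. Send messages that bring the honest players to their states in $\mathcal D_{l-1}$.
\end{enumerate}
\end{minipage}}
\caption{The strategy of $\Adv$. All corruptions of a round precede its coins.}\label{fig:attack}
\end{figure}

\paragraph{The attack is well defined.}
The images of the first and last terms in Step 5 have valencies $0$ and $1$, so $j$ exists. The two terms that produce $\mathcal D$ and $\mathcal D'$ differ only in the state or coin of one player. This player is the pivot if $j=0$. Otherwise it is player $j$, who lies in $B_0\cup B_1$ because $z^0_j\ne z^1_j$. In both cases it is already corrupted.

Both terms contain the true states and coins of all honest players. Hence the states of an honest player in $\mathcal D$ and $\mathcal D'$ differ only through the message it gets from this one corrupted player. $\Adv$ can choose between the two messages separately for each recipient, as Step 6 requires. Finally, the old pair and the record determine $\mathcal D$ and $\mathcal D'$, and hence the new pair.

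The sets $B_0,B_1$ are always good, and $x$ is independent of them. So $\Adv$ gives up in some round with probability at most $2R\delta\le2/n$. After giving up, it corrupts nobody and all records are $\bot$.

\paragraph{The records reveal little.}
Fix $Y_{<r}$, $V'$, $B_0$ and $B_1$. Compare Step 4 with the experiment in which the coins in $B_0$ and $B_1$ are redrawn with no conditioning. Each outcome $(x,z^0,z^1)$ of Step 4 is at most $\eta^{-2}$ times as likely as in this experiment. In the experiment, each $z^{[j]}$ has law $P$. Moreover, for $j\in B_0\cup B_1$, the coin $z^1_j$ is independent of $z^{[j-1]}$. It follows that
\[
\Pr[Y_r=(0,z)]\le\eta^{-2}P(z),\qquad\Pr[Y_r=(j,z,a)]\le\eta^{-2}P(z)P(a).
\]
Let $\Lambda$ be the distribution that picks one of $\bot,0,1,\ldots,n$ uniformly and fills in the remaining entries from $P$. We have shown that the law of $Y_r$ is pointwise at most $e^\kappa\Lambda$. This remains true after averaging over $B_0,B_1$. Since $\Lambda$ does not depend on $V'$,
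\begin{equation}\label{eq:leak}
I(V';Y_r\mid Y_{<r})\le\kappa.
\end{equation}

\paragraph{Counting corruptions.}
Let $\Phi_r$ be the expected divergence from $\nu_\beta$ of the reserve after round $r$, given $Y_{\le r}$. Let $\Phi'_r$ be the same quantity given only $Y_{<r}$. Then $\Phi_0=0$, and \eqref{eq:leak} says that $\Phi_r\le\Phi'_r+\kappa$. By the first part of Claim~\ref{clm:reserve}, the expected number of players ever added to the reserve is at most
\[
8\sum_{r=1}^R(\Phi_{r-1}-\Phi'_r)\le8\sum_{r=1}^R(\Phi_{r-1}-\Phi_r+\kappa)\le8\kappa R.
\]
By the definition of valency, $\KL(\mu^b\|\nu_\alpha)\le(m+1)\ln2\le\kappa$. By the second part of the claim, each round corrupts at most $2\kappa+1$ further players in expectation, counting the pivot. The expected total is therefore at most $\beta n+11\kappa R\le t/125$, by \eqref{eq:budget}.

The actual adversary follows this strategy, but stops if it is about to exceed $t$ corruptions. By Markov's inequality, it completes all $R$ rounds with probability at least $1-1/125-2/n>99/100$. In that case the final configuration $\mathcal C^0$ belongs to a split pair, so exactly $\lfloor n/2\rfloor$ players have decided $1$ in it. Since $t<n/3$, some honest player has decided $1$ and some honest player has not. Agreement has not been reached.

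\paragraph{The remaining case.}
Suppose that the configuration in which all inputs equal $1-b$ has valency $b$. We run the protocol from these inputs, and $\Adv$ maintains a single configuration of valency $b$. It draws only $B_b$, lets the corrupted players follow the protocol with the coins $z^b$, and records $(0,z^b)$. All of the estimates above still apply. If the attack completes and $b=1$, then some honest player has decided $1$ although all inputs were $0$. If it completes and $b=0$, then some honest player has not decided $1$ although all inputs were $1$. Again agreement has not been reached.
\end{proof}

\end{document}
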